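# The cubic law for random sieving: deletion channels, subsequence counts and the KPZ equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Keep each term of a sequence of fair bits independently with probability $x$. We prove that the survivors carry $x^3/12+O(x^{3+\kappa})$ nats of information per original bit, for some $\kappa>0$. This gives the sharp high-deletion asymptotics of the rate of uniformly random codes on the deletion channel. It also gives the sharp asymptotics of the dimension of the sieved Bernoulli convolution of Marynych and Molchanov. The proof couples the number of occurrences of one random word as a subsequence of another to the KPZ equation. The coupling also shows that this number has Tracy–Widom fluctuations when the pattern length slightly exceeds $n^{2/3}$, where $n$ is the length of the text.

## 1. Introduction

### 1.1 The problem and previous results

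Let $X_1,X_2,\dots$ be fair bits. Keep each independently with probability $x$, and call the survivors $Y_1,Y_2,\dots$. Let $\mu_x$ be the law of
$$\Big(\sum_j 2^{1-j}Y_j,\ \sum_i 2^{1-i}X_i\Big).$$
This is the two-point distribution of the sieved Bernoulli convolution with parameter $1/2$, introduced by Marynych and Molchanov [MM]. They proved that $\mu_x$ is singular for $x>0.773$ and that $\dim\mu_x\ge 2-\log_2(1+x)$. They conjectured singularity for all $x$, and equality in the dimension bound.

The two sequences are also the input and output of the deletion channel with deletion probability $1-x$. Let $J_n$ be the number of survivors among the first $n$ letters. The information rate, in nats, is
$$I(x)=\lim_{n\to\infty}\frac1n\, I\big(X_1^n;\,Y_1^{J_n}\big).$$
The limit exists by subadditivity. It is the rate achieved by uniformly random codes, studied since Gallager [Ga]. Section 6 shows that $\dim\mu_x=2-I(x)/\log2$, so the two problems are the same.

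The behaviour of $I(x)$ as $x\to1$ is known [KM]. As $x\to0$, Drmota, Szpankowski and Viswanathan [DSV] proved $I(x)=O(x^{4/3}\log(1/x))$. Even positivity of $I(x)$ for $x\le1/2$ was open until the 2026 paper of Jeong and Pernice [JP], who treated the problem as a directed polymer. Their lower bound and the Taylor expansion of their annealed upper bound give
$$c\,x^{362}\le I(x)\le \big(\tfrac14+o(1)\big)x^3 .$$

The underlying random variable is the number of occurrences of a pattern of length $m$ as a subsequence of a random text of length $n$. Janson and Szpankowski [JS] proved that it is asymptotically normal for typical patterns when $m=o(n^{2/5})$. They conjectured that for all patterns it is asymptotically either normal or log-normal.

### 1.2 Results

We allow any finite alphabet and any memoryless noise. Fix a pair $(A,B)$ of random letters that are not independent. Their alphabets are finite, and their marginal laws $\nu,\nu'$ have full support. Put
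$$\ell(a,b)=\frac{\Pr(A=a,B=b)}{\nu(a)\nu'(b)},\qquad \xi=\ell-1,\qquad \chi=\sum_{a,b}\nu(a)\nu'(b)\,\xi(a,b)^2>0 .$$
The channel has i.i.d. input with law $\nu$. It keeps each letter with probability $x$ and passes each survivor through the conditional law of $B$ given $A$. Without noise, $\chi=q-1$ for every law $\nu$ on $q$ letters. In particular **$\chi=1$ for the binary deletion channel**.

Below, $\kappa>0$ is an absolute constant. Other constants may depend on the law of $(A,B)$.

**Theorem 1 (cubic law).** As $x\to0$,
$$I(x)=\frac{\chi^2}{12}\,x^3+O(x^{3+\kappa}).$$

From now on, $\mathbb P$ and $\mathbb E$ refer to *independent* i.i.d. sequences $X$ and $Y$ with letter laws $\nu$ and $\nu'$. Write $b_n(m)=\binom nm x^m(1-x)^{n-m}$, and define
$$Z_{n,m}=\binom nm^{-1}\sum_{1\le i_1<\dots<i_m\le n}\ \prod_{j=1}^m\ell(X_{i_j},Y_j),\qquad Z_n=\sum_m b_n(m)Z_{n,m}.$$
Without noise, $Z_{n,m}$ is the number of occurrences of $Y_1^m$ in $X_1^n$, divided by its mean given $Y$.

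**Theorem 2 (free energies).** Let $\lambda(p)=p(p^2-1)/24$.

(a) For each $p>0$, the limit $\Lambda_x(p)=\lim_n \frac1n\log\mathbb EZ_n^p$ exists, and
$$\Lambda_x(p)=\chi^2\lambda(p)\,x^3+O_p(x^{3+\kappa}).$$

(b) For each small $x$, almost surely every limit point of $\frac1n\log Z_{n,\lfloor xn\rfloor}$ is
$$-\frac{\chi^2}{24}x^3+O(x^{3+\kappa}),$$
with a deterministic implied constant.

For fair bits, Theorems 1 and 2(b) give the sharp sizes of the two quenched–annealed gaps shown to be positive in [JP].

Let $\mathsf Z$ solve the stochastic heat equation $\partial_t\mathsf Z=\frac12\partial_y^2\mathsf Z+\mathsf Z\dot W$ with $\mathsf Z(0,\cdot)=\delta_0$. Its logarithm is the narrow-wedge solution of the KPZ equation. Put $\mathcal Z_t=\sqrt{2\pi t}\,\mathsf Z(t,0)$.

**Theorem 3 (fluctuations).** Let $m,n\to\infty$ and put $t=\chi^2m^3/n^2$.

(a) If $t\to0$, then $(Z_{n,m}-1)/\sqrt{\operatorname{Var}Z_{n,m}}\Rightarrow N(0,1)$.

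(b) If $t\to t_0\in(0,\infty)$, then $Z_{n,m}\Rightarrow\mathcal Z_{t_0}$.

(c) If $t\to\infty$ and $t\le n^\kappa$, then $(\log Z_{n,m}+t/24)/(t/2)^{1/3}$ converges to the GUE Tracy–Widom law.

In each case the conditional law given $Y$ converges, in probability, to the same limit.

Part (a) extends the normal range from $n^{2/5}$ to the sharp threshold $n^{2/3}$. Part (c) disproves the normal/log-normal dichotomy.

**Corollary 4 (dimension).** For every $x\in(0,1)$, the measure $\mu_x$ is singular and has exact dimension $2-I(x)/\log2$, where $I$ is the fair-bit rate. This is strictly larger than the value conjectured in [MM]. As $x\to0$,
$$\dim\mu_x=2-\frac{x^3}{12\log2}+O(x^{3+\kappa}).$$
For each $p>0$ with $p\ne1$, the $L^p$-dimension of $\mu_x$ is $2-\frac{p(p+1)}{24\log 2}x^3+O_p(x^{3+\kappa})$.

Given the dimension identity, singularity also follows from [JP], and the failure of the conjectured formula is elementary. The substance of the corollary lies in the asymptotics.

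The main step is the following coupling.

**Theorem 5 (coupling).** There is an absolute $\varepsilon\in(0,1)$ with the following property. Let $x$ be small, put $u=x^{-\varepsilon}$, and suppose that
$$T:=nx^3\in[u^{-1},u],\qquad x\,|m-xn|\le u^2 .$$
Then $(X,Y)$ can be coupled with a copy $\mathcal Z$ of $\mathcal Z_{\chi^2T}$, independent of $Y$, so that
$$\mathbb P\Big(|Z_{n,m}-\mathcal Z|>u^{-1}\mathcal Z+e^{-u^2}\Big)\le e^{-u^2}.$$

We take $\kappa=\varepsilon/4$, and make no attempt to optimise these very small exponents. We do not obtain a closed form for $I(x)$ at fixed $x$. The results concern i.i.d. inputs, not the capacity over all inputs.

### 1.3 Method

Two independent alignments of $n$ input letters share about $x^2n/\sqrt{xn}=\sqrt{nx^3}$ matched pairs. The natural unit of time is therefore $x^{-3}$. On this scale the array $\xi(X_i,Y_j)$, although of bounded rank, acts as white noise.

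For polymers in i.i.d. environments, such a limit is the intermediate disorder regime of Alberts, Khanin and Quastel [AKQ1], whose chaos-expansion approach we follow. Nakashima [Na] proved the i.i.d. analogue of the leading term in Theorem 2(b). Those results do not apply to our dependent environment.

A weak limit alone would not give Theorem 1, where $n\to\infty$ before $x\to0$. Cutting the input into blocks costs $O(\log(1/x))$ nats per block. Theorem 5 reaches times $T$ polynomial in $1/x$, which makes this cost negligible. The constant $1/12$ is $\lambda'(1)$.

## 2. Preliminaries

### 2.1 Results used

Let $g(t,y)=(2\pi t)^{-1/2}e^{-y^2/2t}$. We call the two coordinates *time* and *height*. For space-time points $v,w_1,\dots,w_k,v'$ in increasing time order, put
$$\phi_k^{v,v'}(w_1,\dots,w_k)=\frac1{g(v'-v)}\prod_{r=1}^{k+1}g(w_r-w_{r-1}),\qquad w_0=v,\quad w_{k+1}=v'.$$
Set $\phi_k^{v,v'}=0$ otherwise. These are the finite-dimensional densities of the Brownian bridge. For a space-time white noise $W$, put
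$$\mathcal Z(v,v')=1+\sum_{k\ge1}\chi^{k/2}\int\phi_k^{v,v'}\,dW^{\otimes k}.$$

The following facts are standard [AKQ2]. The variable $\mathcal Z(v,v')$ is positive, has mean one, and depends only on the noise between the two times. If those times differ by $T$, it has the law of $\mathcal Z_{\chi^2T}$. Moreover,
$$\mathcal Z(v_0,v_K)=\int\prod_{r=1}^K\mathcal Z(v_{r-1},v_r)\,d\beta, \tag{1}$$
where $\beta$ is the joint law of the positions $v_1,\dots,v_{K-1}$, at fixed intermediate times, of the Brownian bridge from $v_0$ to $v_K$.

We use three theorems about $\mathcal Z_t$ as $t\to\infty$.

* **(K1)** [ACQ] The variable $(\log\mathcal Z_t+t/24)/(t/2)^{1/3}$ converges to the GUE Tracy–Widom law.
* **(K2)** [DT, Theorem 1.1(a)] For each $p>0$, $t^{-1}\log\mathbb E\mathcal Z_t^p\to\lambda(p)$.
* **(K3)** [CG, a consequence of Theorem 1.1] For large $t$, $\mathbb P(\log\mathcal Z_t<-t/24-\sqrt t)\le e^{-t^{1/3}}$.

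We also use two general tools.

* **(H)** Hypercontractivity [OD, Chapters 10–11]. Suppose $f$ is a sum of functions that each depend on at most $2k$ of the letters $X_i,Y_j$, or that $f$ lies in the $k$-th Wiener chaos. Then $\|f\|_p\le(Cp)^k\|f\|_2$ for all $p\ge2$.
* **(G)** Zaitsev's coupling [Za], in the form [BM, (1.1)]. Let $h_i$ be finitely many independent centred vectors in $\mathbb R^D$ with $|h_i|\le a$. For each $s>0$, the sum $\sum h_i$ can be coupled with a centred Gaussian vector $G$ of the same covariance so that
$$\mathbb P\Big(\Big|\sum h_i-G\Big|>s\Big)\le CD^2e^{-cs/(D^2a)}.$$
Here $C$ and $c$ are absolute.

### 2.2 The chain expansion

An increasing $m$-tuple in $\{1,\dots,n\}$ corresponds to a lattice path from $(0,0)$ to $(n,m)$ with steps $(1,0)$ and $(1,1)$. The endpoints of its diagonal steps are its *matches*. A uniformly chosen such path is a *bridge*.

A *$k$-chain* is a set $\gamma=\{(i_r,j_r)\}_{r\le k}\subset[1,n]\times[1,m]$ with both coordinates strictly increasing. Put $\xi_\gamma=\prod_r\xi(X_{i_r},Y_{j_r})$. Let $\psi(\gamma)$ be the probability that every point of $\gamma$ is a match of the bridge. Expanding $\ell=1+\xi$, as in [JS], gives
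$$Z_{n,m}=1+\sum_{k\ge1}f_k,\qquad f_k=\sum_{|\gamma|=k}\psi(\gamma)\xi_\gamma .$$

The function $\xi$ has mean zero in each variable separately. A chain is determined by its set of $i$'s and its set of $j$'s. Hence
$$\mathbb E\,\xi_\gamma\xi_{\gamma'}=\chi^{|\gamma|}\mathbf 1_{\gamma=\gamma'}. \tag{2}$$

Set $(i_0,j_0)=(0,0)$ and $(i_{k+1},j_{k+1})=(n+1,m+1)$. Write $\Delta i_r$ and $\Delta j_r$ for successive differences, and call the $\Delta i_r$ *gaps*. For any value of the parameter $x$ in $b$,
$$\psi(\gamma)=\frac{x^k}{b_n(m)}\prod_{r=1}^{k+1}b_{\Delta i_r-1}(\Delta j_r-1). \tag{3}$$

**Lemma 6.** Let $1\le m\le n/2$, $\alpha=m/n$ and $T=n\alpha^3$. Let $k\ge1$ and $p\ge2$.

(a) $\|f_k\|_p\le(CpT^{1/4})^k(k!)^{-1/4}$. Consequently $\|Z_{n,m}\|_p\le2e^{Cp^4T}$.

(b) If $d<n/(k+1)$, the sum of $\psi(\gamma)^2$ over $k$-chains with some gap at most $d$ is at most $C^kT^{(k-1)/2}(\alpha^3d)^{1/2}$.

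The same bounds hold for the expansion of $\mathcal Z(v,v')$, with $T$ its duration and $\alpha^3d$ replaced by the bound on a time gap.

*Proof.* Take $x=\alpha$ in (3). We have $b_i(j)\le C(\alpha(i+1))^{-1/2}$ for all $i,j$, and $b_n(m)\ge c(\alpha n)^{-1/2}$. Therefore
$$\psi(\gamma)\le (C\alpha^{1/2})^k\sqrt n\,\prod_{r=1}^{k+1}(\Delta i_r)^{-1/2}.$$
For fixed $i_1,\dots,i_k$, the sum of $\psi(\gamma)$ over the $j_r$ is the probability that all the $i_r$ are selected. This is at most $\alpha^k$. So
$$\sum_{j_1,\dots,j_k}\psi(\gamma)^2\le(C\alpha^{3/2})^k\sqrt n\,\prod_{r=1}^{k+1}(\Delta i_r)^{-1/2}. \tag{4}$$

One gap is at least $n/(k+1)$. Choosing it and cancelling it against $\sqrt n$ costs a factor of at most $(k+1)^{3/2}$. The sum over the other $k$ gaps is at most
$$\int_{s_r>0,\ \sum s_r\le n}\ \prod_{r=1}^k s_r^{-1/2}\,ds=\frac{(\pi n)^{k/2}}{\Gamma(k/2+1)}.$$
With (2) and (H), this gives the first bound in (a). The second follows from $\sum_k a^k(k!)^{-1/4}\le2e^{4a^4}$.

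For (b), the small gap differs from the large one. Summing over it gives at most $2\sqrt d$, and each of the remaining $k-1$ gaps gives at most $2\sqrt n$.

In the continuum, replace (4) by the identity
$$\int\phi_k^2\,dy_1\cdots dy_k=(4\pi)^{-k/2}\sqrt T\,\prod_{r=1}^{k+1}(\Delta t_r)^{-1/2}. \qquad\blacksquare$$

## 3. Proof of Theorem 5

We cut time into short blocks. On each block, the discrete and continuum partition functions are close to the same polynomial, evaluated at local averages of their respective noises. We couple these averages and then multiply the blocks together.

### Step 0. Scales

Put
$$p=R=u^3,\qquad \tau=u^{-24},\qquad \eta=u^{-27},\qquad \delta=u^{-240},\qquad \theta=u^{-C_1}.$$
The absolute constant $C_1>240$ is chosen in Step 1. The notation $u^{O(1)}$ always has an absolute exponent that does not depend on $\varepsilon$. We choose $\varepsilon$ last, so that each of the finitely many factors $u^{O(1)}$ below is at most $x^{-1/100}$.

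Place the lattice point $(i,j)$ at the space-time point $(x^3i,\ x(j-xi))$. Each lattice point then occupies area $x^4$. Suppose $(i,j)$ is placed at $(t,y)$, with $\delta/2\le t\le u$ and $|y|\le7R$. Stirling's formula gives
$$b_i(j)=x\,g(t,y)\big(1+O(x^{1/2})\big). \tag{5}$$
Indeed, $j=xi(1+xy/t)$ and $xi=t/x^2$, so all relative errors are $xu^{O(1)}$. Formula (5) remains valid if $(t,y)$ is moved by $O(x)$.

Consider a bridge of slope at most $2x$ and rescaled duration at most $u$. Its position at a given time is hypergeometric, with mean at most $2u/x^2$. Bernstein's inequality holds for this law [Ho]. It bounds the probability of a height deviation $R/2$ from the chord by $2e^{-cR^2/u}$. A union bound over times gives
$$\Pr(\text{the height deviates from the chord by more than }R/2)\le e^{-u^4}. \tag{6}$$
The same bound holds for the Brownian bridge.

Choose $0=n_0<\dots<n_K=n$ so that the times $t_r=x^3n_r$ have spacings in $[\tau,3\tau]$. Then $K\le u^{25}$, and so $K\eta\le u^{-2}$.

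A *cell* is a square $[a\theta,(a+1)\theta)\times[b\theta,(b+1)\theta)$, with $a,b\in\mathbb Z$, contained in $(0,T]\times[-3R,3R]$. There are $D=u^{O(1)}$ cells. Define two vectors indexed by cells:
$$\Xi_S=x^2\sum_{(i,j)\in S}\xi(X_i,Y_j),\qquad \Xi'_S=\sqrt\chi\,W(S).$$

### Step 1. Polynomial approximation in one block

Let $v,v'$ have times $t_{r-1},t_r$ and heights in $[-R-1,R+1]$. Round their heights down to obtain lattice points $\bar v,\bar v'$. Each moves by at most $x$. Let $Z(\bar v,\bar v')$ be the version of $Z_{n,m}$ for bridges from $\bar v$ to $\bar v'$. Its slope is $x(1+O(xR/\tau))$, which lies in $[x/2,2x]$.

Call a tuple of cells $(S_1,\dots,S_k)$ *admissible* if each member of the list $v,S_1,\dots,S_k,v'$ precedes the next by at least $\delta$ in time. Writing $c(S)$ for the centre of $S$, define
$$\Phi_{v,v'}(a)=1+\sum_{k=1}^9\ \sum_{\text{admissible}}\phi_k^{v,v'}\big(c(S_1),\dots,c(S_k)\big)\,a_{S_1}\cdots a_{S_k}.$$

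Two lattice points with time separation at least $\delta$ and heights in $[-3R,3R]$ satisfy $\Delta j\ge\delta x^{-2}-6R/x>0$. So any choice of lattice points from an admissible tuple is a chain between $\bar v$ and $\bar v'$. In particular, **$\Phi_{v,v'}(\Xi)$ uses only the letters of $X$ and $Y$ that lie between $\bar v$ and $\bar v'$.**

We claim that both pairs
$$(U,F)=\big(Z(\bar v,\bar v'),\,\Phi_{v,v'}(\Xi)\big)\qquad\text{and}\qquad (U,F)=\big(\mathcal Z(v,v'),\,\Phi_{v,v'}(\Xi')\big)$$
satisfy
$$\|U-1\|_p\le\tfrac16,\qquad \|U-F\|_p\le\eta/3. \tag{7}$$

Consider the discrete pair. Lemma 6(a) gives $\|f_k\|_p\le(Cu^{-3})^k$. This proves the first inequality. It also shows that the terms with $k\ge10$ have total norm $O(u^{-30})$.

For $k\le9$, let $\bar\phi_k$ equal $\phi_k^{v,v'}(c(S_1),\dots,c(S_k))$ on each admissible product $S_1\times\dots\times S_k$, and zero elsewhere. The degree-$k$ part of $\Phi_{v,v'}(\Xi)$ is $\sum_\gamma x^{2k}\bar\phi_k(\gamma)\xi_\gamma$. It suffices to prove
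$$\sum_{|\gamma|=k}\big(\psi(\gamma)-x^{2k}\bar\phi_k(\gamma)\big)^2=O(u^{-120}). \tag{8}$$
By (2) and (H), the resulting $L^p$ error is $O(p^9u^{-60})=O(u^{-33})$.

*Chains outside the admissible products.* Such a chain has a time gap at most $3\delta$, or a point with height outside $[-2R,2R]$. Chains of the first kind contribute $O(\delta^{1/2})=O(u^{-120})$, by Lemma 6(b). For the second kind, use $\psi^2\le\psi$ and the fact that a path contains at most $n^k$ chains of size $k$. By (6), they contribute at most $n^ke^{-u^4}$.

*Chains inside an admissible product.* By (3) and (5),
$$\psi(\gamma)=x^{2k}\phi_k^{v,v'}(\gamma)\big(1+O(x^{1/2})\big).$$
Here $\phi_k^{v,v'}$ is a product of $k$ conditional Gaussian densities, each with variance at least $\delta/2$. So it and its gradient are bounded by $u^{C_0}$, where $C_0$ is absolute and independent of $C_1$. There are at most $(7Rx^{-4})^k$ such chains. Their contribution is therefore $O(R^9u^{2C_0}(\theta^2+x))$. Choosing $C_1$ large proves (8).

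The continuum pair is treated in the same way, with the Itô isometry in place of (2). For points of height outside $[-2R,2R]$, first discard the configurations with a gap at most $3\delta$. On the rest, use $\phi_k^2\le C\delta^{-k/2}\phi_k$ and (6). This proves (7).

### Step 2. Coupling the noises

Write $\Xi=\sum_i h_i$, where
$$h_i(S)=x^2\sum_{j:\,(i,j)\in S}\xi(X_i,Y_j).$$
This sum has at most $1/x$ terms. Given $X_i$, the terms are independent, centred and bounded. Hence
$$|h_i(S)|\le Cx,\qquad \mathbb E\,h_i(S)^4\le Cx^6 .$$

Given $Y$, the vectors $h_i$ are independent and centred. The conditional covariance of $\Xi$ is
$$\Sigma_{SS'}=\sum_i\mathbb E\big[h_i(S)h_i(S')\mid Y\big].$$
Counting lattice points and using (2) gives $\mathbb E\Sigma_{SS'}=\chi\theta^2\mathbf 1_{S=S'}+O(x)$.

At most $x^{-3}$ summands of $\Sigma_{SS'}$ are nonzero, and each has second moment $O(x^6)$. The $i$-th summand depends only on those $Y_j$ with $|j-xi|\le3R/x$. So summands more than $6Rx^{-2}$ apart are independent, and
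$$\operatorname{Var}\Sigma_{SS'}\le Cx^{-3}\cdot Rx^{-2}\cdot x^6=CRx .$$
Each entry of $\Sigma$ is a sum of functions of at most two letters. By (H) and Markov's inequality, it is within $x^{1/3}$ of its mean except with probability $e^{-p}$. Thus, except with probability $D^2e^{-p}$,
$$\|\Sigma-\chi\theta^2\mathrm{Id}\|_{\rm op}\le x^{1/4}. \tag{9}$$

For each $Y$ satisfying (9), the matrix $\Sigma$ is invertible. Apply (G) conditionally on $Y$, with $a=Cx\sqrt D$ and $s=x^{1/2}$, and write the resulting Gaussian vector as $\Sigma^{1/2}\Gamma$. For other $Y$, let $\Gamma$ be an independent standard Gaussian vector. In both cases $\Gamma$ is standard Gaussian given $Y$, so it is independent of $Y$.

Using fresh randomness, extend the values $W(S)=\theta\Gamma_S$ to a white noise $W$ independent of $Y$.

By (9), $\|\Sigma^{1/2}-\sqrt\chi\,\theta\,\mathrm{Id}\|_{\rm op}\le x^{1/8}$. Hence there is an event $\mathcal G$, of probability at least $1-e^{-p/2}$, on which
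$$|\Gamma|\le p\sqrt D,\qquad |\Xi-\Xi'|\le x^{1/2}+x^{1/8}p\sqrt D\le x^{1/9}.$$
Every $\Phi_{v,v'}$ has degree at most $9$ and has $u^{O(1)}$ coefficients, each of size $u^{O(1)}$. So on $\mathcal G$, simultaneously for all the pairs $v,v'$ of Step 1,
$$|\Phi_{v,v'}(\Xi)-\Phi_{v,v'}(\Xi')|\le x^{1/9}u^{O(1)}\le\eta. \tag{10}$$

### Step 3. Products

Let $(U_r,F_r)_{r\le K}$ be independent pairs satisfying (7), with $U_r\ge0$ and $\mathbb EU_r=1$. Define
$$H_r=\{U_r<\tfrac12\}\cup\{|U_r-F_r|>\eta\},\qquad \mathcal E=\Big(\prod_r U_r+\prod_r(|F_r|+\eta)\Big)\sum_r\mathbf 1_{H_r}.$$
For any numbers $F'_r$ with $|F'_r-F_r|\le\eta$, we have
$$\Big|\prod_r F'_r-\prod_r U_r\Big|\le5K\eta\prod_r U_r+\mathcal E. \tag{11}$$
Indeed, if no $H_r$ occurs, then $|F_r'/U_r-1|\le4\eta$ for all $r$. Otherwise (11) is the triangle inequality.

By Markov's inequality, $\mathbb P(H_r)\le2\cdot3^{-p}$. In the $r$-th term of $\mathcal E$, use Cauchy–Schwarz on the $r$-th factor and independence on the others. This gives
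$$\mathbb E\,\mathcal E\le CK(1+2\eta)^K3^{-p/2}\le e^{-p/2}. \tag{12}$$

### Step 4. Summing over intermediate positions

Let $v_0=(0,0)$ and $v_K=(T,x(m-xn))$, and put $\mathcal Z=\mathcal Z(v_0,v_K)$. This has the required law and is independent of $Y$.

Call a choice of points $v_1,\dots,v_{K-1}$ at times $t_1,\dots,t_{K-1}$ a *skeleton*. Let $\mathcal W$ be the set of skeletons whose rounded heights all lie in $[-R,R]$.

By (5), the bridge probability of a lattice skeleton in $\mathcal W$ is $1+O(Kx^{1/2})$ times the $\beta$-measure of the skeletons that round to it. The Markov property of the bridge and (1) therefore give
$$Z_{n,m}=\big(1+O(Kx^{1/2})\big)\int_{\mathcal W}\prod_r Z(\bar v_{r-1},\bar v_r)\,d\beta+\mathcal E_1,$$
$$\mathcal Z=\int_{\mathcal W}\prod_r\mathcal Z(v_{r-1},v_r)\,d\beta+\mathcal E_2 .$$
Here $\mathcal E_1,\mathcal E_2\ge0$ are the contributions from outside $\mathcal W$. By (6), each has mean at most $e^{-u^4}$.

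Fix a skeleton in $\mathcal W$. The $K$ discrete pairs from Step 1 use disjoint sets of letters, so they are independent. The $K$ continuum pairs use disjoint time strips, so they too are independent.

On $\mathcal G$, by (10), we may apply (11) to each of these two families with the same numbers $F'_r=\Phi_{v_{r-1},v_r}(\Xi)$. Add the two inequalities and integrate over $\mathcal W$. On $\mathcal G$ we obtain
$$|Z_{n,m}-\mathcal Z|\le Cu^{-2}(Z_{n,m}+\mathcal Z)+\mathcal E_3,$$
where $\mathcal E_3\ge0$ and $\mathbb E\,\mathcal E_3\le Ce^{-p/2}$ by (12). Since $p=u^3$, rearranging and applying Markov's inequality to $\mathcal E_3$ proves Theorem 5. $\blacksquare$

## 4. Proofs of Theorems 1 and 2

### 4.1 Moments

Cutting the input into $K$ blocks of length $n$ gives
$$Z_{Kn}=\sum_{m_1,\dots,m_K}\ \prod_{r=1}^K b_n(m_r)Z^{(r)}_{n,m_r}. \tag{13}$$
For each fixed $(m_r)$, the factors $Z^{(r)}_{n,m_r}$ use disjoint letters. They are therefore independent copies of the variables $Z_{n,m_r}$.

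The same decomposition with two unequal blocks shows that $M_n=\max_m b_n(m)^p\,\mathbb EZ_{n,m}^p$ is supermultiplicative. It grows at most exponentially, and $M_n\le\mathbb EZ_n^p\le(n+1)^{p+1}M_n$. So $\Lambda_x(p)$ exists, and for every $n$,
$$\max_m b_n(m)^p\,\mathbb EZ_{n,m}^p\ \le\ e^{n\Lambda_x(p)}\ \le\ \sum_m b_n(m)^{\min(p,1)}\,\mathbb EZ_{n,m}^p. \tag{14}$$
The upper bound follows from (13), by subadditivity of $z\mapsto z^p$ when $p\le1$ and by Jensen's inequality when $p\ge1$.

The next proposition contains Theorem 2(a).

**Proposition 7.** Fix $p_0\ge2$, and let $u=x^{-\varepsilon}$. Uniformly for $u^{-1/2}\le p\le p_0$,
$$\Lambda_x(p)=\chi^2\lambda(p)\,x^3+O\big(x^3u^{-1}\log u\big).$$

*Proof.* Put $G(T)=\log\mathbb E\mathcal Z_{\chi^2T}^p$, and take $n$ with $T=nx^3\in[u/4,u]$. By (K1) and (K2), $|G(T)|\le Cu$ uniformly in $p\le p_0$.

Call $m$ *central* if $x|m-xn|\le u^2$. For central $m$, outside the exceptional event of Theorem 5,
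$$Z_{n,m}\le2\mathcal Z+e^{-u^2},\qquad \mathcal Z\le2Z_{n,m}+2e^{-u^2}.$$
The exceptional event contributes at most $e^{Cu-u^2/2}$ to either $p$-th moment, by Cauchy–Schwarz and Lemma 6(a). Also $e^{-pu^2}\le e^{-u^{3/2}}$. Both errors are negligible compared with $e^{G(T)}$. Hence
$$\log\mathbb EZ_{n,m}^p=G(T)+O(1)\qquad\text{for central }m.$$

For noncentral $m$, Bernstein's inequality gives $b_n(m)\le2e^{-cu^3}$. Put $L=\max\ell$ and $C_2=2eL^{p_0}$. There are two cases.

* If $p\le1$ or $m\le C_2xn$, then $\mathbb EZ_{n,m}^p\le e^{Cu}$, by Jensen's inequality or Lemma 6(a).
* Otherwise, $b_n(m)\,\mathbb EZ_{n,m}^p\le(exn/m)^mL^{p_0m}\le2^{-m}$.

So the noncentral terms contribute $O(e^{-u^2})$ to the right side of (14).

The binomial mode is central and has mass at least $1/(n+1)$. Since $\log n=O(\log u)$, (14) yields
$$n\Lambda_x(p)=G(nx^3)+O(\log u)\qquad\text{whenever } nx^3\in[u/4,u]. \tag{15}$$

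Now fix $T=nx^3\in[u/2,u]$. Given $T'\ge T$, choose $x'$ such that $n'=T'/x'^3$ is an integer and $u'=x'^{-\varepsilon}\in[2T',4T']$. Since $u'\ge u$, our value of $p$ is allowed for $x'$. Applying (15) at $x'$ to both $n'$ and $2n'$ gives
$$G(2T')=2G(T')+O(\log T').$$
Divide by $2T'$, sum over $T'=2^kT$ for $k\ge0$, and use (K2). This gives
$$G(T)/T=\chi^2\lambda(p)+O(T^{-1}\log T),$$
uniformly in $p$. Substituting into (15) completes the proof. $\blacksquare$

### 4.2 Proof of Theorem 1

Run the channel on an infinite input, and let $Y$ be its infinite output. Conditioning on the set of survivors shows that $Z_n$ is the density of the joint law of $(X_1^n,Y)$ with respect to the product of its marginals. Thus $I(X_1^n;Y)=\mathbb E[Z_n\log Z_n]$.

Also $I(X_1^n;Y_1^{J_n})=I(X_1^n;(Y,J_n))$, which differs from $I(X_1^n;Y)$ by at most $\log(n+1)$. Hence
$$I(x)=\lim_{n\to\infty}\frac1n\,\mathbb E[Z_n\log Z_n].$$

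The convex function $p\mapsto\log\mathbb EZ_n^p$ vanishes at $p=1$, and its derivative there is $\mathbb E[Z_n\log Z_n]$. So for $0<s<1$,
$$-\frac{\Lambda_x(1-s)}s\le I(x)\le\frac{\Lambda_x(1+s)}s .$$
Take $s=u^{-1/2}$. Since $\lambda(1\pm s)=\pm s/12+O(s^2)$, Proposition 7 gives
$$I(x)=\frac{\chi^2}{12}x^3+O\big(x^3u^{-1/2}\log u\big). \qquad\blacksquare$$

### 4.3 Proof of Theorem 2(b)

Write $M=\lfloor xN\rfloor$, and let $N\to\infty$.

*Upper bound.* We have $b_N(M)Z_{N,M}\le Z_N$ and $b_N(M)\ge cN^{-1/2}$. By Markov's inequality and Borel–Cantelli, almost surely
$$\limsup_N\frac1N\log Z_{N,M}\le\frac{\Lambda_x(p)}p .$$
Take $p=u^{-1/3}$. By Proposition 7, the right side is $-\chi^2x^3/24+O(x^3u^{-2/3}\log u)$.

*Lower bound.* Put
$$m=\lfloor u/(2x^2)\rfloor,\qquad n=\lfloor m/x\rfloor-1,\qquad t=\chi^2nx^3.$$
By Theorem 5 and (K3), the probability
$$\pi_0=\mathbb P\big(Z_{n,m}<\tfrac12e^{-t/24-\sqrt t}\big)$$
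is smaller than every fixed power of $x$ as $x\to0$.

We embed $Y$ in $X$ in rounds. Each round reads the next $m$ letters of $Y$ and the next $n$ letters of $X$.

* If their $Z_{n,m}$ is at least $\frac12e^{-t/24-\sqrt t}$, use all embeddings of the one block in the other. Their total weight is $\binom nmZ_{n,m}$.
* Otherwise, discard these $n$ letters of $X$. Match each of the $m$ letters $Y_j$ to the next unread $X_i$ with $\ell(X_i,Y_j)\ge1$. This embedding has weight at least $1$.

Since $\mathbb E\ell(X_1,b)=1$ for every $b$, each greedy match reads a bounded expected number of letters. The rounds are i.i.d., and on average each uses at most $n+Cm\pi_0<m/x$ letters of $X$.

By the strong law, for large $N$ the first $\lfloor M/m\rfloor$ rounds leave a fixed positive fraction of $X_1^N$ unread. Fewer than $m$ letters of $Y_1^M$ remain. By Borel–Cantelli, for all large $N$ they can be matched greedily in that final segment. Concatenating the embeddings gives, almost surely,
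$$\liminf_N\frac1N\log\Big[\binom NMZ_{N,M}\Big]\ge\frac xm(1-\pi_0)\Big(\log\binom nm-\frac t{24}-\sqrt t-1\Big).$$

Let $h$ be the binary entropy function. Then $\log\binom nm=\frac mxh(x)+O(\log n)$ and $\frac1N\log\binom NM\to h(x)$. Therefore
$$\liminf_N\frac1N\log Z_{N,M}\ge-\frac{\chi^2}{24}x^3-O(x^3u^{-1/2}). \qquad\blacksquare$$

## 5. Proof of Theorem 3

Put $x=m/n$ and $T=nx^3=mx^2$, so that $t=\chi^2T$.

**Parts (b) and (c).** Since $\kappa=\varepsilon/4$, Theorem 5 applies for large $n$. By positivity in (b), and by (K1) in (c), we have $\mathcal Z\ge e^{-Cu}$ with probability tending to one. Hence $\log Z_{n,m}-\log\mathcal Z\to0$ in probability.

Part (b) follows from the continuity in law of $t\mapsto\mathcal Z_t$, and part (c) from (K1). The conditional statements follow because $\mathcal Z$ is independent of $Y$.

**Part (a).** Given $Y$, the variable $f_1=\sum_i\sum_j\psi(i,j)\xi(X_i,Y_j)$ is a sum over $i$ of independent centred terms bounded by $Cx$. Its conditional variance is
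$$V=\sum_{j,j'}Q_{jj'}\,k(Y_j,Y_{j'}),$$
where
$$Q_{jj'}=\sum_i\psi(i,j)\psi(i,j'),\qquad k(b,b')=\mathbb E\,\xi(X_1,b)\xi(X_1,b').$$

The matrix $Q$ is positive semidefinite, with nonnegative entries and row sums $x$. The kernel $k$ is bounded and centred in each variable. Thus
$$\mathbb EV=\chi\operatorname{tr}Q,\qquad \operatorname{Var}V\le C\operatorname{tr}Q^2\le Cx\operatorname{tr}Q.$$

Each $\psi(i,\cdot)/x$ is a shifted hypergeometric law with variance at most $m$. By Chebyshev's inequality and Cauchy–Schwarz,
$$\operatorname{tr}Q\ge c\,nx^2/\sqrt m=c\,x\sqrt m=c\sqrt T .$$
So $V/\mathbb EV\to1$ in probability, and $x^2/\mathbb EV\to0$. Lindeberg's theorem, applied given $Y$, shows that $f_1/\sqrt{\mathbb EV}$ is asymptotically standard normal.

By (2) and Lemma 6(a), $\sum_{k\ge2}f_k$ is orthogonal to $f_1$ and has variance $O(T)=o(\mathbb EV)$. This proves (a). $\blacksquare$

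**Failure of the dichotomy.** By the conditional form of (c), there are deterministic patterns whose log-counts in a random text have a Tracy–Widom limit on a diverging scale. These counts are not asymptotically log-normal, by convergence of types. Nor are they asymptotically normal: a nonnegative asymptotically normal sequence, divided by its centring constants, tends to $1$ in probability.

## 6. Proof of Corollary 4

Take fair bits without noise. Write $\mathbb P_x$ and $\mathbb E_x$ for the law of the channel and its expectation.

The variable $Z_n$ depends only on $X_1^n$ and $Y_1^n$. These two words specify a dyadic square of side $2^{1-n}$ in $[0,2]^2$. By Section 4.2, its mass is
$$\mu_x(\text{square})=4^{-n}Z_n. \tag{16}$$

Under $\mathbb P_x$, the sequence $\log\big(b_n(J_n)Z_{n,J_n}\big)$ is superadditive over the i.i.d. sequence of letters and retention marks. It is $O_x(n)$ in absolute value. Moreover, $\log b_n(J_n)=o(n)$ almost surely and in mean, and $\mathbb E_x\log Z_{n,J_n}=I(X_1^n;Y_1^{J_n})$. Kingman's theorem gives $\frac1n\log Z_{n,J_n}\to I(x)$ almost surely.

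We also have $Z_n\ge b_n(J_n)Z_{n,J_n}$ and
$$\mathbb E_x\big[Z_n/Z_{n,J_n}\big]=\sum_m b_n(m)\,\mathbb E\big[Z_n\mathbf 1_{Z_{n,m}>0}\big]\le1 .$$
By Borel–Cantelli, $\frac1n\log Z_n\to I(x)$ holds $\mathbb P_x$-almost surely. Dyadic squares and balls give the same local dimension almost everywhere. So by (16), $\mu_x$ has exact dimension $2-I(x)/\log2$, and Theorem 1 gives its asymptotics.

Further sieving cannot increase information, so $I$ is nondecreasing. By Theorem 1 it is therefore positive on $(0,1)$, and $\mu_x$ is singular.

The output $Y_1^{J_n}$ has entropy at most $xn\log2+\log(n+1)$. Hence $I(x)\le x\log2<\log(1+x)$ for $0<x<1$. The dimension thus exceeds $2-\log_2(1+x)$.

Finally, by (16), the sum of the $p$-th powers of the masses of the squares is $4^{-n(p-1)}\mathbb EZ_n^p$. The $L^p$-dimension is therefore
$$2-\frac{\Lambda_x(p)}{(p-1)\log2},$$
and Theorem 2(a) completes the proof. $\blacksquare$

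## References

[ACQ] G. Amir, I. Corwin, J. Quastel, Probability distribution of the free energy of the continuum directed random polymer in 1+1 dimensions, *Comm. Pure Appl. Math.* 64 (2011).

[AKQ1] T. Alberts, K. Khanin, J. Quastel, The intermediate disorder regime for directed polymers in dimension 1+1, *Ann. Probab.* 42 (2014).

[AKQ2] T. Alberts, K. Khanin, J. Quastel, The continuum directed random polymer, *J. Stat. Phys.* 154 (2014).

[BM] P. Berthet, D. M. Mason, Revisiting two strong approximation results of Dudley and Philipp, in *High Dimensional Probability*, IMS (2006); arXiv:math/0612701.

[CG] I. Corwin, P. Ghosal, Lower tail of the KPZ equation, *Duke Math. J.* 169 (2020); arXiv:1802.03273.

[DSV] M. Drmota, W. Szpankowski, K. Viswanathan, Mutual information for a deletion channel, *Proc. IEEE ISIT* (2012).

[DT] S. Das, L.-C. Tsai, Fractional moments of the stochastic heat equation, *Ann. Inst. H. Poincaré Probab. Statist.* 57 (2021); arXiv:1910.09271.

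[Ga] R. G. Gallager, *Sequential decoding for binary channels with noise and synchronization errors*, MIT Lincoln Laboratory report (1961).

[Ho] W. Hoeffding, Probability inequalities for sums of bounded random variables, *J. Amer. Statist. Assoc.* 58 (1963).

[JP] R. Jeong, F. Pernice, The random subsequence model and uniform codes for the deletion channel, arXiv:2604.07234 (2026).

[JS] S. Janson, W. Szpankowski, Hidden words statistics for large patterns, arXiv:2003.09584 (2020).

[KM] Y. Kanoria, A. Montanari, Optimal coding for the binary deletion channel with small deletion probability, *IEEE Trans. Inform. Theory* 59 (2013).

[MM] A. Marynych, I. Molchanov, Sieving random iterative function systems, *Bernoulli* 27 (2021); arXiv:1904.13292.

[Na] M. Nakashima, Free energy of directed polymers in random environment in 1+1-dimension at high temperature, *Electron. J. Probab.* 24 (2019); arXiv:1611.04720.

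[OD] R. O'Donnell, *Analysis of Boolean Functions*, Cambridge University Press (2014).

[Za] A. Yu. Zaitsev, On the Gaussian approximation of convolutions under multidimensional analogues of S. N. Bernstein's inequality conditions, *Probab. Theory Related Fields* 74 (1987).
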